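# Intrinsic volumes of simplices in a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every sufficiently large dimension $d$, and for every $k\in\{1,\dots,d\}$, the regular simplex is the only simplex of largest $k$-th intrinsic volume in a given ball. Consequently, for large $n$, correlating $n$ standard Gaussian points in $\mathbb R^k$ raises the expected volume of their convex hull by at most the factor $(n/(n-1))^{k/2}$, which is attained. The proof compares $V_k$ with $V_{k-1}$ at a maximizer. It rests on a sharp inequality between the barycentre and the boundary measure of a simplicial cone, in which an orthocentric cone is extremal.

**Keywords.** Regular simplex, intrinsic volume, external angle, orthocentric cone, Gaussian polytope, log-concavity.

**MSC 2020.** Primary: 52A40, 60D05; Secondary: 52A39, 52A55, 60E15.

## 1 Introduction and main results

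### 1.1 Simplices in a ball

The intrinsic volumes of a polytope $S$ are given in terms of its $k$-dimensional faces and their external angles by
$$V_k(S)=\sum_{F\in\mathcal F_k(S)}\operatorname{Vol}_k(F)\,\gamma(F,S).$$
Kabluchko and Schange [5] expressed the angles of orthocentric simplices as one-dimensional integrals. No comparable formula is available for general simplices, which makes extremal problems difficult. The basic one asks which simplex in the unit ball $\mathbb B^d$ has the largest $V_k$.

The natural candidate is the inscribed regular simplex $\Delta$. Its extremality is classical for $k=d$ and is due to Tanner [13] for $k=d-1$. The case $k=1$ is the simplex mean width conjecture, see [4]. It was proved in 2026 by Mulgund [7, 8], and by a different method by Jin, Li, Tan and Wang [3]. These papers compare the distributions of support functions, from which the case $k=2$ also follows. We know of no published solution for $3\le k\le d-2$.

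**Theorem 1.1 (Extremality of the regular simplex).** *There is $d_0$ such that for all $d\ge d_0$, all $k\in\{1,\dots,d\}$ and every $d$-dimensional simplex $S\subseteq\mathbb B^d$,*
$$V_k(S)\le V_k(\Delta).$$
*Equality holds only if $S$ is congruent to $\Delta$.*

In these dimensions $\Delta$ therefore also maximizes the Wills functional and the volume of every parallel body. The number $d_0$ does not depend on $k$, but it comes from a compactness argument and is not explicit. Finitely many pairs $(d,k)$ remain undecided here.

### 1.2 Gaussian polytopes

Let $g_1,\dots,g_n$ be independent standard Gaussian vectors in $\mathbb R^k$, and let $[\dots]$ denote the convex hull.

**Theorem 1.2 (Correlated Gaussian polytopes).** *Let $n>d_0$ and $1\le k<n$. Let $X_1,\dots,X_n\in\mathbb R^k$ be centred and jointly Gaussian with $\mathbb E[X_iX_j^\top]=\rho_{ij}I_k$ and $\rho_{ii}\le1$. Then*
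$$\mathbb E\operatorname{Vol}_k[X_1,\dots,X_n]\le\Big(\frac n{n-1}\Big)^{k/2}\,\mathbb E\operatorname{Vol}_k[g_1,\dots,g_n].$$
*Equality holds if $\rho_{ii}=1$ and $\rho_{ij}=-1/(n-1)$ for $i\ne j$.*

### 1.3 An extremal property of orthocentric cones

Let $C\subseteq\mathbb R^m$ be a *simplicial cone*, that is, the positive hull of a basis. Let $g$ be a standard Gaussian vector and let $\alpha$ denote the solid angle. Put
$$z(C)=\big\|\mathbb E[g\mid g\in C]\big\|,\qquad p(C)=\frac1{\sqrt{2\pi}\,\alpha(C)}\sum_{C'\in\mathcal F_{m-1}(C)}\alpha(C').$$
For $\kappa>0$, let $C_\kappa\subseteq\mathbb R^m$ be the cone whose unit inner facet normals have pairwise scalar products $1/(\kappa+1)$. This is the orthocentric cone $C_m(-\kappa-m;1,\dots,1;1,\dots,1)$ of [5]. The normal cone of $\Delta$ at a $(k-1)$-face is $C_k$, with $m=d+1-k$.

**Theorem 1.3 (Barycentre and boundary of a cone).** *There is $n_0$ with the following property. For all integers $k\ge3$, $m\ge1$ with $k+m\ge n_0$, there are $c_0>0$ and $c_1\ge0$ such that*
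$$z(C)\le c_0+c_1\,p(C)$$
*for every simplicial cone $C\subseteq\mathbb R^m$, with equality for $C=C_k$.*

Section 3 deduces Theorem 1.1 from Theorem 1.3, by an argument valid in every dimension. Theorem 1.2 is proved in Section 4, and Theorem 1.3 in Sections 5 and 6.

Several devices come from earlier work. Adding a Gaussian coordinate to turn the extremizer into a product was used by Barthe [1] and Mulgund [7]. Lemma 5.2 is a differential form of the comparison with centred truncated Gaussians in [7], which is related to the centred correlation inequality of Nakamura and Tsuji [9]. Tangent inequalities in the offsets of the facets appear in [8]. The kernel $\tau$ in Section 5.4 goes back to Stein [12].

## 2 Facts from convex geometry

### 2.1 Cones and angles

We write $N(F)$ for the normal cone of a simplex at a face $F$, and $\gamma(F)=\alpha(N(F))$. The volume of $F$ in its own dimension is $|F|$. If a simplicial cone $C$ has facets $C^{(j)}$ with unit inner normals $\nu_j$, the divergence theorem gives
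$$\mathbb E[g\,\mathbf 1_{g\in C}]=\frac1{\sqrt{2\pi}}\sum_j\alpha(C^{(j)})\,\nu_j.\tag{2.1}$$
The next identity is a higher Schläfli formula; compare [2, 11].

**Lemma 2.1.** *Along a smooth family of $d$-simplices, $\mathrm dV_k=\sum_{F\in\mathcal F_k}\gamma(F)\,\mathrm d|F|$.*

*Proof.* For $k\ge d-1$ the angles are constant. Otherwise let $\theta(F,F')$ be the dihedral angle of a $(k+2)$-face $F'$ at $F$. Schläfli's formula for $N(F)$ reads $\mathrm d\gamma(F)=-\frac1{2\pi}\sum_{F'\supset F}\gamma(F')\,\mathrm d\theta(F,F')$. For the Euclidean simplex $F'$ it reads $\sum_{F\subset F'}|F|\,\mathrm d\theta(F,F')=0$. Hence $\sum_F|F|\,\mathrm d\gamma(F)=0$. ∎

### 2.2 Log-concave functions

Marginals of log-concave functions are log-concave [10]. We also use the following standard facts about a log-concave density $q$ on $\mathbb R$ with standard deviation $\sigma$.

- Its maximum is of order $1/\sigma$ and is at most $1/\sigma$. Its mode is within $O(\sigma)$ of the mean, and it decays exponentially on the scale $\sigma$.
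- Its distribution function is log-concave, so $q'(u)\int_{-\infty}^uq\le q(u)^2$. The right tail behaves symmetrically.
- If smooth log-concave densities converge to a smooth positive limit, then they converge locally uniformly together with their first derivatives.

## 3 Intrinsic volumes of inscribed simplices

Put $\lambda=(d+1)/d$, so that the edges of $\Delta$ have length $\sqrt{2\lambda}$.

### 3.1 An inequality for a single face

Let $F=[v_0,\dots,v_k]$ be a simplex with vertices on the unit sphere and barycentric coordinates $\ell_0,\dots,\ell_k$. Let $y_F$ be its centroid and $c_F$ the projection of $0$ onto $\operatorname{aff}F$. Put
$$Q_F=\sum_i\|\nabla\ell_i\|^2,\qquad R_F^2=1-\|y_F\|^2=\frac1{k+1}\sum_i\|v_i-y_F\|^2,\qquad e_F=\|y_F-c_F\|.$$

**Lemma 3.1.** *We have $\lambda^2Q_F-2k\lambda+(k+1)R_F^2\ge4e_F^2$. Equality holds only if all edges of $F$ have length $\sqrt{2\lambda}$.*

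*Proof.* The vectors $x_i=v_i-c_F$ have the common squared norm $R^2=R_F^2+e_F^2\le1$. Put $\varepsilon_i=\ell_i(c_F)-\frac1{k+1}$. Then
$$\sum_i\varepsilon_i=0,\qquad\sum_i\varepsilon_ix_i=c_F-y_F,\qquad\langle\nabla\ell_i,x_i\rangle=\frac k{k+1}-\varepsilon_i.$$
The vectors $w_i=(1-2\varepsilon_i)x_i$ have mean $\bar w=\frac{k+3}{k+1}(y_F-c_F)$. Since $\sum_i\nabla\ell_i=0$,
$$0\le\sum_i\|\lambda\nabla\ell_i-w_i+\bar w\|^2=\lambda^2Q_F-2k\lambda+(k+1)R_F^2-4(\lambda-R^2)\sum_i\varepsilon_i^2-\frac{4(k+2)}{k+1}e_F^2.$$
This proves the inequality. Equality forces $e_F=0$ and $\lambda\nabla\ell_i=x_i$. Then $\|v_i-v_j\|^2=\lambda\langle\nabla\ell_i-\nabla\ell_j,v_i-v_j\rangle=2\lambda$. ∎

### 3.2 Maximizers

Write $\operatorname{Av}$ for the average over the $k$-faces of $S$ with weights $|F|\gamma(F)/V_k(S)$.

**Lemma 3.2.** *Let $\varepsilon\ge0$, and let the $d$-simplex $S$ maximize $V_kV_d^{\varepsilon}$ among the simplices in $\mathbb B^d$. Then its vertices lie on the unit sphere, $0\in S$, and $\lambda\operatorname{Av}Q_F\le k$.*

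*Proof.* An interior vertex could be moved outwards along an edge, enlarging $S$. If $0\notin S$, a small translation would move all vertices into the open ball. This proves the first two claims.

Let $v_i$ and $w_i$ be the vertices of $S$ and $\Delta$. The points $(v_i,\sqrt s\,w_i)/\sqrt{1+s}$ span a $d$-simplex of circumradius at most $1$. Before the rescaling, every squared edge length has grown by $2\lambda s$. So the logarithm of the volume of a $j$-face $F$ has derivative $(\lambda Q_F-j)/2$ at $s=0$. By maximality and Lemma 2.1,
$$(\lambda\operatorname{Av}Q_F-k)+\varepsilon(\lambda Q_S-d)\le0.$$
The barycentric coordinates of $S$ satisfy $d=\sum_i\langle\nabla\ell_i,v_i\rangle\le\sqrt{(d+1)Q_S}$. Hence the second term is nonnegative. ∎

### 3.3 Comparison of consecutive intrinsic volumes

Let $S$ be inscribed in the unit sphere, with $0\in S$. For a $(k-1)$-face $G$ put
$$b_G=\mathbb E[g\,\mathbf 1_{g\in N(G)}],\qquad\pi_G=|G|\,\langle b_G,y_G\rangle\ge0,$$
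where $g$ is standard Gaussian in $\operatorname{lin}N(G)$. The facets of $N(G)$ are the cones $N(F)$ with $G\subset F\in\mathcal F_k$. The corresponding inner normal is the outer normal of $F$ at $G$. By (2.1) and the divergence theorem in each $F$, every smooth vector field $Z$ satisfies
$$\sum_G\int_G\langle b_G,Z\rangle=\frac1{\sqrt{2\pi}}\sum_F\gamma(F)\int_F\operatorname{div}_FZ.\tag{3.1}$$
The choice $Z(y)=y$ gives
$$\Pi:=\sum_G\pi_G=\frac{k\,V_k(S)}{\sqrt{2\pi}}.\tag{3.2}$$

**Proposition 3.3.** *Let $3\le k\le d$ and $d+1\ge n_0$. If $S$ is as above and $\lambda\operatorname{Av}Q_F\le k$, then*
$$\frac{V_k(S)}{V_k(\Delta)}\le\frac{V_{k-1}(S)}{V_{k-1}(\Delta)}.$$
*The inequality is strict unless $S$ is congruent to $\Delta$.*

*Proof.* Apply (3.1) to $Z(y)=\|y\|^2y$, for which $\operatorname{div}_FZ=k\|y\|^2+2\|y-c_F\|^2$. The mean of $\|y-y_F\|^2$ over a $j$-simplex $F$ is $R_F^2/(j+2)$. We obtain
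$$\sum_G\frac{\pi_G}\Pi\Big(1-\frac k{k+1}R_G^2\Big)=1-\frac1k\operatorname{Av}\big[(k-1)R_F^2-2e_F^2\big].$$
Since $2(k+1)/(k-1)\le4$, Lemma 3.1 gives
$$\operatorname{Av}\big[(k-1)R_F^2-2e_F^2\big]\ge\frac{k-1}{k+1}\operatorname{Av}\big[2k\lambda-\lambda^2Q_F\big]\ge\frac{(k-1)k\lambda}{k+1}.$$
This is strict unless $S$ is congruent to $\Delta$, because all weights in $\operatorname{Av}$ are positive. Consequently
$$\sum_G\frac{\pi_G}\Pi\|y_G\|^2\le r_k^2:=1-\frac{(k-1)\lambda}k.$$
By Jensen's inequality,
$$\frac\Pi{r_k}\le\sum_{G:\,\pi_G>0}\frac{\pi_G}{\|y_G\|}\le\sum_G|G|\,\gamma(G)\,z(N(G)).$$
The facets of $F$ have volumes $k|F|\,\|\nabla\ell_i\|$. Therefore
$$\sum_G|G|\,\gamma(G)\,p(N(G))=\Pi\operatorname{Av}\sum_i\|\nabla\ell_i\|\le\Pi\sqrt{k(k+1)/\lambda}.$$
Theorem 1.3, applied to each $N(G)$, now yields
$$\Pi\Big(\frac1{r_k}-c_1\sqrt{k(k+1)/\lambda}\Big)\le c_0V_{k-1}(S).$$
For $S=\Delta$ every step is an equality. In particular the bracket is positive, and the claim follows from (3.2). ∎

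*Proof of Theorem 1.1.* Take $d_0=\max(n_0,2)$ and use induction on $k$. We first show that a maximizer $S$ as in Lemma 3.2 satisfies $V_k(S)\le V_k(\Delta)$, strictly unless it is congruent to $\Delta$. For $k\ge3$ this follows from Proposition 3.3 and the induction hypothesis.

For $k\le2$ put $M=\max_i\langle g,v_i\rangle\ge0$. By (3.2), $V_1(S)=\sqrt{2\pi}\,\mathbb EM$. Gaussian integration by parts on $N(\{v_i\})$ in the direction $v_i$, summed over $i$, gives
$$\mathbb EM^2-1=\frac1{\sqrt{2\pi}}\sum_{G\in\mathcal F_1}\pi_G=\frac{V_2(S)}\pi.$$
Mulgund [8, Theorem 1.1] proved that, for each $t>0$, the vertices of $\Delta$ maximize $\mathbb P[M>t]$ among all systems of $d+1$ unit vectors, uniquely up to isometry. This settles $k\le2$.

For $\varepsilon>0$ a nondegenerate maximizer exists by compactness. Hence every simplex $S\subseteq\mathbb B^d$ satisfies $V_k(S)V_d(S)^\varepsilon\le V_k(\Delta)V_d(\mathbb B^d)^\varepsilon$. Letting $\varepsilon\downarrow0$ proves the inequality. A simplex attaining equality is a maximizer for $\varepsilon=0$, so it is congruent to $\Delta$. ∎

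## 4 Applications to Gaussian polytopes

*Proof of Theorem 1.2.* Write $\rho_{ij}=\langle v_i,v_j\rangle$. Tsirelson's formula, see [6, Section 2], states that
$$\mathbb E\operatorname{Vol}_k[X_1,\dots,X_n]=\frac{k!\operatorname{Vol}_k(\mathbb B^k)}{(2\pi)^{k/2}}\,V_k([v_1,\dots,v_n]).$$
The polytope on the right is congruent to a possibly degenerate simplex in $\mathbb B^{n-1}$. By continuity, the inequality of Theorem 1.1 applies to it. Finally, $\Delta$ is congruent to $\sqrt{n/(n-1)}\,[e_1,\dots,e_n]$, where the $e_i$ are orthonormal. ∎

The angle formula of [5] makes the bounds explicit. With $\Phi$ the standard normal distribution function,
$$V_k(\Delta)=\lambda^{k/2}\binom{d+1}{k+1}\frac{\sqrt{k+1}}{k!}\int_{\mathbb R}\Phi\Big(\frac x{\sqrt{k+1}}\Big)^{d-k}\mathrm d\Phi(x).$$

## 5 Comparison with orthocentric cones

By (2.1), the ratio $z(C_\kappa)/p(C_\kappa)$ equals $\delta_\kappa:=\sqrt{(\kappa+m)/(m(\kappa+1))}$. This section proves a nonlinear form of Theorem 1.3.

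**Proposition 5.1.** *Let $\kappa\ge2$ be real and let $\kappa+m$ be sufficiently large. If a simplicial cone $C\subseteq\mathbb R^m$ satisfies $z(C)\ge\delta_\kappa\,p(C)$, then $z(C)\le z(C_\kappa)$.*

### 5.1 Preparation

Define functions of $s\in\mathbb R$ by
$$a=\Phi'/\Phi,\qquad\mu=s+a,\qquad\omega=a\mu,\qquad b=\mu+a-1/\mu.$$
The density proportional to $e^{sx-x^2/2}$ on $[0,\infty)$ has value $a(s)$ at $0$, mean $\mu(s)$ and variance $\mu'(s)$. Differentiation gives
$$a'=-\omega,\qquad\mu'=1-\omega\in(0,1),\qquad\omega'=-\omega b,\qquad b=\mu-\mu'/\mu.$$

We claim that $\mu^2/(1+2\mu^2)<\mu'<\mu^2$. As a function of $\mu\in(0,\infty)$, the variance $V=\mu'$ satisfies
$$\mathrm dV/\mathrm d\mu=(1-V)(\mu^2/V-1)/\mu.$$
If $V\ge\mu^2$ somewhere, then $V$ stays bounded away from $0$ for all smaller $\mu$. This contradicts $\mu>0$ as $s\to-\infty$. Next, $V-\mu^2/(1+2\mu^2)$ has positive derivative wherever it is nonpositive. If it were nonpositive somewhere, it would have a negative limit as $\mu\downarrow0$, contradicting $V>0$.

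Since $b'=2\mu'-1+\mu'/\mu^2$, the claim implies
$$0<b<\mu,\qquad b'>0,\qquad a''>0,\qquad(1/\mu)'>-1.\tag{5.1}$$
As $\mathrm d\omega/\mathrm da=b$, it follows that $\omega$ is a concave function of $a$.

**Lemma 5.2.** *Let $n_1,\dots,n_m$ be linearly independent unit vectors. For $x\in\mathbb R^m$ put $P(x)=\mathbb P[\langle n_j,g\rangle\le x_j\text{ for all }j]$ and $\xi=\nabla\log P(x)$. Then, for every $s\in\mathbb R$,*
$$\langle\xi,x\rangle+\Big\|\sum_j\xi_jn_j\Big\|^2\le m\,\omega(s)+b(s)\sum_j\big(\xi_j-a(s)\big).$$

*Proof.* Condition $g$ on the polyhedron. Its mean becomes $-\sum_j\xi_jn_j$. So the left side is $\sum_j\xi_j\,\mathbb EY_j$, where $Y_j=x_j-\langle n_j,g\rangle$.

The density of $Y_j$ on $[0,\infty)$ is $e^{-y^2/2}$ times a log-concave function, and it equals $\xi_j$ at $0$. Choose $s_j$ with $a(s_j)=\xi_j$. The ratio of this density to the truncated Gaussian density with parameter $s_j$ is log-concave and equals $1$ at $0$. It is therefore at least $1$ on an initial interval and at most $1$ afterwards. Hence $\mathbb EY_j\le\mu(s_j)$, and by concavity
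$$\xi_j\,\mathbb EY_j\le\omega(s_j)\le\omega(s)+b(s)(\xi_j-a(s)).\qquad∎$$

### 5.2 Sections of a cone

**Lemma 5.3.** *Let $\kappa>0$ and $z(C)\ge\delta_\kappa p(C)$. There is a smooth concave function $f(t,r)$ on $\mathbb R^2$, of at most quadratic growth and with $f_t>0$, such that*
$$\big(1+\mu(s)(t-s)\big)f_t-\mu(s)\big(b(s)-r\big)f_r\le m\,a(s)\qquad(s,t,r\in\mathbb R).\tag{5.2}$$
*Moreover, put $\theta(t)=f_t(t,0)$ and $D(t)=f_r(t,0)$. Let $\mathsf E$ denote integration against the probability density $\varrho(t)\propto e^{-\kappa t^2/2+f(t,0)}$. Then*
$$z(C)=\sqrt{\kappa(\kappa+m)/m}\ \mathsf Et,\qquad\mathsf ED\le0.$$
*For $C=C_\kappa$ we have $f(t,r)=m\log\Phi(t)$.*

*Proof.* Consider $C\times\mathbb R\subseteq\mathbb R^{m+1}$. Let $u_1$ be the unit vector in the direction of $\mathbb E[g\mid g\in C]$, and let $u_2$ be the new coordinate vector. Put
$$u_3=\frac{\sqrt m\,u_1+\sqrt\kappa\,u_2}{\sqrt{m+\kappa}},\qquad u_4=\frac{\sqrt m\,u_2-\sqrt\kappa\,u_1}{\sqrt{m+\kappa}}.$$
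Write the inner normals of $C$ as $\nu_j=\beta_ju_3-\sqrt{1-\beta_j^2}\,n_j$, with $\beta_j\in(0,1)$ and linearly independent unit vectors $n_j\perp u_3$. In the hyperplane $\langle g,u_3\rangle=\sqrt\kappa\,t$, the cone is given by
$$\langle n_j,g\rangle\le t\,x_j,\qquad x_j:=\frac{\sqrt\kappa\,\beta_j}{\sqrt{1-\beta_j^2}}=\sqrt m\,\langle n_j,u_4\rangle.$$

Define $f(t,r)=\log P\big((t-r)x+r(1,\dots,1)\big)$. This function is concave by [10], with $f_t=\sum_j\xi_jx_j$ and $f_r=\sum_j\xi_j(1-x_j)$. Projection onto $u_4$ gives
$$\Big\|\sum_j\xi_jn_j\Big\|^2\ge f_t^2/m\ge2a(s)f_t-m\,a(s)^2.$$
Inserting this into Lemma 5.2 and multiplying by $\mu(s)$ gives (5.2).

The density $\varrho$ is that of $\langle g,u_3\rangle/\sqrt\kappa$ given $g\in C\times\mathbb R$. This gives the formula for $z(C)$. The $j$-th facet contributes $p_j=\mathsf E\xi_j/\sqrt{1-\beta_j^2}$ to $p(C)$, so
$$\mathsf ED=\sum_jp_j\Big(\sqrt{1-\beta_j^2}-\sqrt\kappa\,\beta_j\Big).$$
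By (2.1), $\sum_jp_j\beta_j=\sqrt{m/(m+\kappa)}\,z(C)\ge p(C)/\sqrt{\kappa+1}$. Jensen's inequality yields $\mathsf ED\le0$. For $C_\kappa$, the $n_j$ are orthonormal and all $x_j=1$. ∎

We record two consequences. Let $s<s'$ and $t'\in\mathbb R$. By (5.2), the derivative of $f$ along the curve
$$s\mapsto\Big(s+\frac{a(s')}{a(s)}(t'-s'),\ \frac{\omega(s)-\omega(s')}{a(s)}\Big)$$
is at most $ma(s)$. The curve ends at $(t',0)$. Integrate, and bound $f$ at the initial point by its tangent plane at $(t,0)$. For every $t$ this gives
$$f(t',0)-f(t,0)\le m\log\frac{\Phi(s')}{\Phi(s)}+\theta(t)\Big[s-t-\frac{a(s')}{a(s)}(s'-t')\Big]+D(t)\,\frac{\omega(s)-\omega(s')}{a(s)}.\tag{5.3}$$

Next, let $\varrho_0\propto e^{-U}$ with $U(t)=\kappa t^2/2-m\log\Phi(t)$. This is the density belonging to $C_\kappa$. Let $\bar t$ be its mean and $t_*>0$ its mode, so that $ma(t_*)=\kappa t_*$. Since $\kappa\bar t=m\int a\varrho_0\ge ma(\bar t)$, we have $\bar t\ge t_*$. A star denotes evaluation at $t_*$. Note that $\mu_*\asymp1+t_*$. By (5.2),
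$$H:=b_*D-(t-t_*)\theta-(\theta-\kappa t_*)/\mu_*\ge0.$$
Integration by parts gives $\mathsf E[\theta\phi]=\mathsf E[\kappa t\phi-\phi']$ for Lipschitz $\phi$. Together with $\mathsf ED\le0$, this yields
$$\mathsf EH+\kappa\,\mathsf E(t-t_*)^2+\kappa\,(t_*+1/\mu_*)\,\mathsf E(t-t_*)\le1.\tag{5.4}$$

### 5.3 The limit shape of a counterexample

Suppose that Proposition 5.1 fails. Then there is a sequence of cones with $\kappa\ge2$, $\kappa+m\to\infty$ and
$$\mathsf ED\le0,\qquad\mathsf Et>\bar t.\tag{5.5}$$
We pass to subsequences freely. We may assume that either $\kappa\to\infty$, or $\kappa$ converges and $\mu_*\to\infty$.

Put $u=\mu_*(t-t_*)$ and $\vartheta=\theta/\mu_*$. Let $q$ be the density of $u$ and $\sigma$ its standard deviation. Then $q'/q=\vartheta-\kappa t/\mu_*$. By (5.4),
$$\mathsf EH\le1,\qquad0\le\mathsf Eu=O(1/\kappa),\qquad\sigma\le\mu_*/\sqrt\kappa.$$
For bounded $u$ we have $U''=\kappa+m\omega\asymp\kappa\mu_*^2$. If $\mu_*\to\infty$, then also $a/a_*\to e^{-u}$, and both $\mu/\mu_*$ and $b/\mu_*$ are $1+O(\mu_*^{-2})$.

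**Lemma 5.4.** *If $\kappa\to\infty$, then $\sigma\to0$. If $\kappa$ converges, then $q$ converges to the density proportional to $\exp(-\kappa u-\kappa e^{-u})$, where $\kappa$ now denotes the limit.*

In the second case the rescaled density $\varrho_0$ has the same limit. Its mean is $\bar u=\log\kappa-\psi(\kappa)$, where $\psi=\Gamma'/\Gamma$.

*Proof.* If $\mu_*$ is bounded, then $\sigma\to0$ by the bound above. So let $\mu_*\to\infty$.

*Step 1: a rescaled form of (5.3).* For $x>0$ put
$$\Theta_x=\frac{f(t+x/\mu_*,0)-f(t,0)}{1-e^{-x}},$$
and put $\Theta_0=\vartheta$. We claim that, for fixed $v\in\mathbb R$ and $x\ge0$,
$$\Theta_x\le H+(1+v)\vartheta+\kappa(e^{-v}-1)+\mathcal E,\qquad\mathsf E|\mathcal E|=o(\kappa).\tag{5.6}$$
Apply (5.3) with $s=t_*+v/\mu_*$ and $s'-s=t'-t=x/\mu_*$, and divide by $1-a(s')/a(s)$. For $x=0$ use (5.2) instead. Since $\mathrm d\omega/\mathrm da=b$, the result is
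$$(1+o(1))\Theta_x\le(1+o(1))\kappa e^{-v}+v\vartheta-(t-t_*)\theta+(1+O(\mu_*^{-2}))\,b_*D.$$
Now insert the definition of $H$. The error bound follows from $\mathsf E\vartheta=O(\kappa)$ and $\mathsf E[|t-t_*|\theta]\le2+\sqrt\kappa\,t_*$. Both estimates come from (5.4) and integration by parts.

*Step 2: the width.* Suppose that $\kappa\to\infty$ and $\sigma\ge c>0$, or that $\kappa$ is bounded and $\sigma\to\infty$. Between the quantiles $1/4$ and $7/8$ of $q$ we have $|q'/q|\le8/\sigma$ and $t-t_*=O(1)$. Hence $\vartheta=\kappa(1+o(1))$ there. The quantiles $3/4$ and $7/8$ are at least $\sigma/8$ apart. For fixed $x\le\sigma/8$, (5.6) with $v=0$ gives
$$\frac\kappa2\Big(\frac x{1-e^{-x}}-1\Big)-o(\kappa)\le\mathsf E(\Theta_x-\vartheta)^+\le1+o(\kappa).$$
This is impossible: take $x=c/8$ in the first case and $x$ large in the second. It remains to treat bounded $\kappa$, for which $\sigma$ is now known to be bounded.

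*Step 3: passage to the limit.* By (5.6) with $x=0$ and $v=-L$,
$$\mathsf E(\vartheta-\kappa e^L/L)^+\le(1+o(1))/L.$$
So $\vartheta$ is uniformly integrable, and the densities $q$ are bounded and equicontinuous. They converge to a continuous log-concave density $e^{-\kappa u}y(u)$ with $y$ nondecreasing. In the rest of the proof, $\mathsf E$, $\vartheta=y'/y$ and $\Theta_x$ refer to this limit. In particular $\mathsf E\vartheta=\kappa$.

Put $\Theta=\sup_x\Theta_x$. Use (5.6) for rational $x,v$ and optimize over them. Along a subsequence, almost everywhere on the support,
$$\liminf H\ge\Theta-2\vartheta+\kappa+\vartheta\log(\vartheta/\kappa)\ge\vartheta\log(\Theta/\kappa)-\vartheta+\kappa.$$
Fatou's lemma, (5.4) and (5.5) give
$$\mathsf E[\vartheta\log(\Theta/\kappa)]\le1-\kappa\,\mathsf Eu\le1-\kappa\bar u=\kappa\big(\psi(\kappa+1)-\log\kappa\big).\tag{5.7}$$

*Step 4: the opposite inequality.* Let $Z$ have density $y'(u)e^{-\kappa u}/\kappa$, and let $X$ be an independent exponential variable of rate $\kappa$. Then (5.7) says that $\mathbb E\log\Theta(Z)\le\psi(\kappa+1)$.

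The pair $(Z,Z+X)$ has density $y'(u)e^{-\kappa u'}$ on $\{u<u'\}$. Hence $y(Z)/y(Z+X)$ is uniform on $[0,1]$. Also, $1-e^{-X}$ has the beta distribution with parameters $1$ and $\kappa$. Therefore
$$\mathbb E\log\Theta_X(Z)=\mathbb E\log\log\frac{y(Z+X)}{y(Z)}-\mathbb E\log(1-e^{-X})=\psi(\kappa+1).$$
It follows that $\Theta_X(Z)=\Theta(Z)$ almost surely, and that $\mathsf Eu=\bar u$. The first fact gives $\log y=\mathrm{const}-ce^{-u}$ on the support, which is all of $\mathbb R$ by continuity. The second gives $c=\kappa$. ∎

### 5.4 An exact inequality

We shall contradict (5.5) by proving $\mathsf Et-\bar t\le K\,\mathsf ED$ with some $K>0$. Put
$$\tau(t)=\frac1{\varrho_0(t)}\int_t^\infty(x-\bar t)\varrho_0(x)\,\mathrm dx,\qquad\text{so that}\quad\tau U'-\tau'=t-\bar t.$$

**Lemma 5.5.** *For $\kappa>1$, the function $\tau$ is bounded and nondecreasing, and $a\tau$ is nonincreasing. Thus $0\le\tau'\le\mu\tau$.*

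*Proof.* For $\phi=c$ or $\phi=c/a$ with $c>0$,
$$(\tau-\phi)(t)\,\varrho_0(t)=\int_t^\infty\big(x-\bar t+\phi'-\phi U'\big)\varrho_0\,\mathrm dx,$$
and both sides vanish at $\pm\infty$. For $\phi=c$ the bracket is convex, so $\tau-c$ cannot pass from positive to negative values.

For $\phi=c/a$ the bracket is $x-\bar t+c(m+1)-c(\kappa-1)x/a(x)$. It is concave, because $1+x/a(x)=\int_0^\infty ye^{xy-y^2/2}\,\mathrm dy$. So $a\tau-c$ cannot pass from negative to positive values. As $c$ is arbitrary, both monotonicity claims follow. Finally, $\tau(+\infty)=1/\kappa$. ∎

Put $\Lambda(t)=f(t,0)-m\log\Phi(t)$, $W=\tau\varrho$ and $A=\tau\mu b$. The function $A$ is increasing. Integration by parts and (5.2) with $s=t$ give
$$\mathsf Et-\bar t=\int_{\mathbb R}W\Lambda',\qquad W\Lambda'\le A\,D\varrho.\tag{5.8}$$
If $A$ were constant, we would be done. The following construction uses the concavity of $f$ to replace $A$ by a constant.

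Fix $t_1<t_*$ with $g_1:=(\varrho'/\varrho)(t_1)>0$. Write $a_1,\mu_1,\omega_1,A_1$ for values at $t_1$. For $t\ge t_1$ put
$$\chi(t)=\exp\Big(-\int_{t_1}^t(W'/W)^-\Big),$$
where $x^-=\max(-x,0)$. Both $\chi$ and $\chi/W$ are nonincreasing. Let $t_2$ be a random variable with $\mathbb P[t_2>t]=\chi(t)$, and put
$$\eta=1-\frac{\mathbb E\,\omega(t_2)}{\omega_1},\qquad r_0(s)=\frac{\omega(s)-\mathbb E\,\omega(t_2)}{a(s)}\ge\eta\,\mu(s)\quad(s\le t_1).$$
For $t\le t_1$ define $h(t)$ by
$$m\log\Phi(t+h(t))=f(t,0)-\Lambda(t_1).$$
Then $t+h(t)$ increases to $t_1$, and $h(t)>0$ exactly when $\Lambda(t)>\Lambda(t_1)$. For a constant $K$ put
$$w=\int_{-\infty}^{t_1}\frac{K-A\mathbf 1_{h\le0}}{r_0(t+h^+)}\,\varrho\,\mathrm dt,\qquad\widetilde W=W-w\chi,\qquad M(t)=\int_{t_1}^t\big(K\varrho-\mu b\widetilde W\big)a.$$
We choose $K$ as the unique solution of the linear equation $M(\infty)=0$, that is,
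$$K\int_{t_1}^\infty a\varrho+\eta\,\omega_1w=\int_{t_1}^\infty Aa\varrho.\tag{5.9}$$

**Lemma 5.6.** *Suppose that*

1. *$A_1\le K\le\eta$ and $w<W(t_1)$;*
2. *$K(4+3\kappa\mu_1/g_1)\le\eta\,\mu_1(\bar t-t_1)$;*
3. *$\widetilde W'M\le Ka\varrho\,\widetilde W$ on $[t_1,\infty)$.*

*Then $\mathsf Et-\bar t\le K\,\mathsf ED$.*

*Proof.* *Step 1: the range $t\ge t_1$.* The function $\mu b\widetilde W/\varrho=A(1-w\chi/W)$ is positive and nondecreasing. Hence $M\ge0$. Put $r=M/(a\widetilde W)$ and $c=r'+\mu(b-r)$. Differentiating $M=a\widetilde Wr$ gives
$$\widetilde Wc+\widetilde W'r=K\varrho.$$
By condition 3, $c\ge0$.

Let $Y(t)=f(t,r(t))-f(t,0)$. By (5.2) with $s=t$, we have $(\Lambda+Y)'\le c\,f_r(t,r)$. By concavity, $f_r(t,r)\le Y/r\le D$, where $Y/r$ means $D$ if $r=0$. Therefore
$$\widetilde W\Lambda'+(\widetilde WY)'\le(\widetilde Wc+\widetilde W'r)\,Y/r\le KD\varrho.$$
We have $Y(t_1)=0$. Since $a\tau$ is nonincreasing, $M(t)\le a(t)\tau(t)\int_t^\infty\mu^2\varrho$. So $r$ grows at most polynomially, and $\widetilde WY\to0$ at $+\infty$. With $I=\int_{t_1}^\infty\chi\Lambda'=\mathbb E\Lambda(t_2)-\Lambda(t_1)$, we obtain
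$$\int_{t_1}^\infty W\Lambda'-wI\le K\int_{t_1}^\infty D\varrho.\tag{5.10}$$

*Step 2: the range $t\le t_1$.* All remaining integrals are over subsets of $(-\infty,t_1]$. Apply (5.3) with $s=t+h^+$ and $s'=t'=t_2$, and average over $t_2$. This gives
$$D\ge\frac{I-\theta h^+}{r_0(t+h^+)}.$$
Use this bound with weight $K-A\mathbf 1_{h\le0}\ge0$, and use (5.8) on $\{h\le0\}$. Then
$$K\int D\varrho\ge wI+\int_{h\le0}W\Lambda'-B,\qquad B:=K\int_{h>0}\frac{\theta h\varrho}{r_0(t+h)}.$$
Put $\varrho_+=(1-e^{\Lambda(t_1)-\Lambda})^+\varrho$. Integration by parts gives $\int_{h>0}W\Lambda'=-\int(\bar t-t)\varrho_+$. In view of (5.8) and (5.10), it suffices to prove
$$B\le\int(\bar t-t)\varrho_+.\tag{5.11}$$

*Step 3: proof of (5.11).* The measure $\theta\varrho\,\mathrm dt$ is a constant multiple of $e^{-\kappa t^2/2}\,\mathrm de^{f(t,0)}$. For $s=t+h>t$,
$$he^{-\kappa t^2/2}=\int_t^s\big(1+\kappa x(s-x)\big)e^{-\kappa x^2/2}\,\mathrm dx.$$
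For fixed $x$, the condition $t<x<s$ means $e^{\Lambda(t_1)}\Phi(x)^m<e^{f(t,0)}<e^{f(x,0)}$. It implies $s-x\le h(x)$ and $r_0(s)\ge\eta\mu(x)$. The function $x^+/\mu(x)$ is nondecreasing, so Fubini's theorem gives
$$B\le\frac K\eta\int\Big(\frac1\mu+\frac{\kappa t_1^+}{\mu_1}\,h\Big)\varrho_+.$$

Let $h_0=\max(1/g_1,1/(ma_1))$. Where $h>h_0$ we have $\Lambda-\Lambda(t_1)\ge ma_1h\ge1$, and hence $\varrho\le2\varrho_+$. Since $\varrho\le h_0\varrho'$ and $h'\ge-1$,
$$\int(h-h_0)^+\varrho\le h_0\int(h-h_0)^+\varrho'\le h_0\int_{h>h_0}\varrho\le2h_0\int\varrho_+.$$
Thus $\int h\varrho_+\le3h_0\int\varrho_+$. Moreover $\kappa t_1^+h_0\le1+\kappa\mu_1/g_1$, because $\kappa t_1\le ma_1$. By (5.1), $1/\mu(t)\le1/\mu_1+t_1-t$. Altogether,
$$B\le\frac K\eta\int\Big(\frac{4+3\kappa\mu_1/g_1}{\mu_1}+t_1-t\Big)\varrho_+.$$
Conditions 1 and 2 now give (5.11). ∎

To verify the conditions we need two estimates for $w$. They follow from $\varrho(t)\le\varrho(t_1)e^{g_1(t-t_1)}$ and the bound on $1/\mu$ just used:
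$$|\eta\,\omega_1w|\le(|K|+A_1)\,\frac{a_1\varrho(t_1)}{g_1}\Big(1+\frac{\mu_1}{g_1}\Big),\qquad\frac w{W(t_1)}\le\frac K{\eta A_1}\,\frac{\mu_1}{g_1}\Big(1+\frac{\mu_1}{g_1}\Big)\ \text{ if }K\ge0.\tag{5.12}$$

Condition 3 is automatic where $W'\le0$, since then $\widetilde W'\le0$. By Lemma 5.5, $W'/W\le\mu+\varrho'/\varrho$. The right side is decreasing, because $\mu'<1$ and $(\varrho'/\varrho)'\le-\kappa$.

Lemma 5.5 also gives $Aa=O\big(A_*a_*(1+u^2)\big)$ on each fixed half-line $u\ge-L$. This justifies passing to the limit in the integrals in (5.9).

### 5.5 The case when $\kappa\to\infty$

Let $t_1$ correspond to $u=-\varepsilon$, with $\varepsilon>0$ small and fixed. By Lemma 5.4, $q$ concentrates at $0$. Hence $q(-\varepsilon)\to0$ and $g_1/\mu_1\to\infty$, and eventually $W'<0$ for $u\ge\varepsilon$. Since $\chi=1$ to the left of the mode of $\varrho$, the number $\eta$ stays bounded away from $0$.

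The equation for $\tau$ and Lemma 5.5 give $\tau\sim(t-t_*)/U'(t)$ for fixed $u\ne0$. So on bounded $u$-intervals $A\asymp1/\kappa$, and $\log A$ is uniformly Lipschitz in $u$. Moreover $\limsup A_1/A_*<1$. For bounded $\mu_*$ this holds because $\mu b$ is strictly increasing. For $\mu_*\to\infty$ it holds because $\kappa A\to u/(1-e^{-u})$.

Now (5.9) and (5.12) give $K\sim A_*\asymp1/\kappa$ and $w/W(t_1)\to0$. Conditions 1 and 2 follow.

For condition 3, consider a point with $W'>0$, so that $|u|\le\varepsilon$. There
$$M\le\big(O(\varepsilon)+o(1)\big)Ka\int_{-\infty}^t\varrho,\qquad\frac{\widetilde W'}{\widetilde W}\le(1+o(1))\Big(\mu+\frac{\varrho'}\varrho\Big).$$
Log-concavity gives $(\varrho'/\varrho)\int_{-\infty}^t\varrho\le\varrho(t)$.

We also have $\mu\int_{-\infty}^t\varrho=O(\sigma)\varrho(t)$. To the left of the mode this follows from log-concavity of the distribution function. To the right of the mode, $\varrho'/\varrho>-\mu$ shows that $\varrho(t)\asymp\max\varrho\asymp\mu_*/\sigma$.

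So condition 3 holds if $\varepsilon$ is small enough, and Lemma 5.6 contradicts (5.5).

### 5.6 The case when $\kappa$ is bounded

Let $t_1$ correspond to $u=-L$, with $L$ large and fixed. We pass to the limit along the sequence, using Lemma 5.4, and write $q$ for the limit density. Then $A$ tends to
$$A_\infty(u)=\frac1{q(u)}\int_u^\infty(x-\bar u)q(x)\,\mathrm dx.$$
Also $g_1/\mu_1\to\kappa(e^L-1)$, $\ \mu_1(\bar t-t_1)\to L+\bar u$, and $\liminf\eta\ge1-e^{-L}$.

We have $\int e^{-u}q=1$ and $\int A_\infty e^{-u}q=1/\kappa$. Furthermore $A_\infty(-L)\sim Le^{-L}/\kappa$ as $L\to\infty$. By (5.9) and (5.12), the limit of $K$ tends to $1/\kappa\le1/2$ as $L\to\infty$, and the limit of $w/W(t_1)$ is $O(1/L)$. So conditions 1 and 2 hold for large $L$.

For $u\ge1$ we eventually have $W'<0$, because $1-\kappa(1-e^{-1})<0$. On $[-L,1]$ all terms in condition 3 converge uniformly after rescaling. It is therefore enough to prove a strict inequality in the limit.

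Denote the limits of $\mu_*\widetilde W$ and $M/a_*$ again by $\widetilde W$ and $M$, now as functions of $u$. The required inequality is
$$\widetilde W'M<Ke^{-u}q\,\widetilde W,\qquad\text{where }M'=(Kq-\widetilde W)e^{-u},\quad M(-L)=0.$$
For $u\ge\bar u$ the left side is nonpositive. For $x=\bar u-u>0$ we have $\widetilde W'=xq$, so we must show that $\Xi=Ke^{-u}\widetilde W/x-M$ is positive. Now $\Xi(-L)>0$ and
$$\Xi'=e^{-u}\widetilde W\Big(1-\frac Kx+\frac K{x^2}\Big)\ge e^{-u}\widetilde W\Big(1-\frac K4\Big)>0.$$
So Lemma 5.6 again contradicts (5.5). This completes the proof of Proposition 5.1. ∎

## 6 The linear inequality for cones

### 6.1 Preparation

We use Laplace's method with parameters in the following standard form. Consider a family of smooth phases $\Psi(u,x)$, convex in $u$, with $x$ in a compact interval. Assume that their minimum points stay bounded. Assume also that, uniformly over the family, all derivatives are locally bounded, $\Psi_{uu}$ is locally bounded away from $0$, and the $x$-derivatives grow at most polynomially.

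Then the mean of a smooth function of polynomial growth under the density proportional to $e^{-\Psi/\varepsilon}$ is smooth in $(x,\varepsilon)$ for $0\le\varepsilon\le1$, with uniformly bounded derivatives. At $\varepsilon=0$ it equals the value of the function at the minimum point.

*Proof of Theorem 1.3.* The case $m=1$ is trivial. Suppose that the theorem fails along a sequence with $m\ge2$ and $k+m\to\infty$.

Attach to each cone the point $(X,Y)=(p/z,1/z)$. The desired inequality reads $c_0Y+c_1X\ge1$. So it suffices to find a line of negative slope through the point of $C_k$ with no point below it. Both axes may be rescaled.

We shall find a decreasing function $\zeta$ on a half-line, with $\zeta''>0$ and $\zeta\to\infty$ at the left endpoint, such that the following hold. Here $X_\infty$ is the limit of the abscissa of $C_k$.

- **(a)** For each $X$ in the domain of $\zeta$, all points with abscissa at most $X$ have ordinate at least $\zeta(X)-o(1)$.
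- **(b)** Over a fixed neighbourhood of $X_\infty$, no point lies below the graph of some convex function through the point of $C_k$. The tangent of this function there converges to the tangent of $\zeta$ at $X_\infty$.

The tangent in (b) is eventually the required line. Near $X_\infty$ this follows from (b). For large $X$ the line is negative. On the remaining range it follows from (a), applied at finitely many points, and the strict convexity of $\zeta$.

### 6.2 The case when $m/k\to\infty$

Rescale so that $C_k$ has the point $(1,1)$, and let $\varepsilon=\lim1/k$. Write $\kappa=xk$, and define $t_*$ and $u$ using the parameter $k$. Then $t_*\to\infty$.

In the variable $u$, the density $\varrho_0$ of $C_\kappa$ is proportional to $e^{-k\Psi}$, where $\Psi\to xu+e^{-u}$ locally with all derivatives. By Laplace's method, the mean of $u$ is bounded in $C^2$ on compact intervals of $x>0$. Hence $\bar t/t_*\to1$ in $C^2$. By Lemma 5.3, the point of $C_\kappa$ converges in $C^2$ to
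$$\Big(\sqrt{\tfrac{x+\varepsilon}{1+\varepsilon}},\ \tfrac1{\sqrt x}\Big).$$
This curve is the graph of $\zeta(X)=((1+\varepsilon)X^2-\varepsilon)^{-1/2}$, which has the required properties.

For fixed $x>0$, (5.4) shows that $z(C)\ge\delta_\kappa p(C)$ implies $z(C)\le(1+o(1))z(C_\kappa)$. This gives (a). For $x\in[2/3,3/2]$ we have $\kappa\ge2$, so Proposition 5.1 gives (b).

### 6.3 The case when $m/k$ is bounded

Now $k\to\infty$. Use the coordinates $(X/\sqrt m,\sqrt m\,Y)$, and let the graph of $\zeta$ be the curve
$$s\mapsto\big(\sqrt{a(s)/\mu(s)},\ 1/\sqrt{\omega(s)}\big).$$
Its abscissa decreases in $s$, and its slope is $-1/(2\omega/b-a)<0$. The derivative of $2\omega/b-a$ is $-\omega-2\omega b'/b^2<0$. Hence $\zeta''>0$.

Apply Lemma 5.2 with $x=0$ and with $s$ defined by $p(C)=ma(s)$. This gives $z(C)^2\le m\omega(s)$, so no point lies below the graph of $\zeta$. This proves (a). The orthant lies on the graph, at abscissa $1$.

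For (b), take the curve traced by the cones $C_\kappa$ to the left of abscissa $1$, and continue it by $\zeta$ to the right. By Proposition 5.1, no point lies below it wherever $\kappa$ is sufficiently large.

Suppose first that $m\to\infty$. Put $x=m/\kappa$ and $\varepsilon=1/\kappa$. Since $\kappa\bar t=m\int a\varrho_0$, the point of $C_\kappa$ is
$$\Big(\sqrt{\tfrac{1+\varepsilon}{1+x}},\ \tfrac1{\sqrt{1+x}\,\int a\varrho_0}\Big),\qquad\varrho_0(t)\propto e^{-(t^2/2-x\log\Phi(t))/\varepsilon}.$$
By Laplace's method this point is smooth in $(x,\varepsilon)$ up to $\varepsilon=0$, where it traces the graph of $\zeta$. Along $\varepsilon=x/m$, the curve therefore converges to that graph in $C^2$ for bounded $x$. It lies above the graph and meets it at abscissa $1$. So the continued curve is eventually convex near $X_\infty$, and (b) holds.

Suppose finally that $m$ is constant, so that $X_\infty=1$. The cones whose normals have equal pairwise scalar products form a smooth family through the orthant, and the abscissa is a regular parameter for it. Their curve lies above the graph of $\zeta$ on both sides of $1$ and touches it at $1$. It therefore has the same tangent there, and its second derivative is at least $\zeta''(1)>0$. So (b) holds on a small neighbourhood of $1$.

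In every case the required line exists, which is a contradiction. ∎
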